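# Identification of Production Function, Markup, and Conduct under Oligopoly from Revenue Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that revenue and input data nonparametrically identify production functions and markups in an oligopoly whose mode of competition is unknown. Technology is recovered without any firm's first-order condition. Productivity may be non-neutral, firms may have monopsony power, and demand shocks may be persistent and correlated with productivity. Identification comes from the symmetry that consumer optimization imposes on the effects firms have on each other's revenues. Given the market's unobserved state, the data determine all output elasticities of all firms up to at most one parameter. If the industry's goods are weakly separable from other consumption, this parameter is the familiar scale normalization. For generic preferences with income effects it disappears: markup levels and returns to scale are identified without output prices, output quantities, a model of conduct, or constant returns. Market-level variation in input prices suffices for these results. With Hicks-neutral productivity and quasi-linear utility, that variation can be replaced by a rank condition, which we verify for nested CES Cournot and Bertrand competition. The same data distinguish Cournot competition, Bertrand competition, and collusion.

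## 1 Introduction

> *[I]f the revenue elasticity is used in place of the output elasticity, then the estimand underlying the ratio estimator does not contain any information about the markup.*
>
> — Bond, Hashemi, Kaplan, and Zoch (2020 working paper, abstract)

The production approach measures a markup as an output elasticity divided by an input's share of revenue (Hall, 1988; De Loecker and Warzynski, 2012). Its appeal is that the researcher need not know how firms compete (Fernald et al., 2026). The elasticity, however, refers to physical output, and most datasets record only sales. The resulting difficulty has been understood since Marschak and Andrews (1944) and Klette and Griliches (1996). Bond et al. (2021) and Van Dijcke (2023) state it as a failure of identification.

The closest positive result is due to Chow, Kasahara, and Sugita (2026, hereafter CKS), building on Kasahara and Sugita (2020). They identify technology and markups from revenue up to scale, and they fix the scale by assuming local constant returns. Their argument requires monopolistic competition, scalar Hicks-neutral productivity, and competitive input markets. They leave the removal of each restriction open, and note that under oligopoly their first-order conditions do not suffice without a full equilibrium model. Two questions therefore remain. Can revenue data identify technology when conduct is unknown? Can they identify the level of markups when returns to scale are unknown?

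This paper answers both questions affirmatively, in a model with none of the three restrictions. The idea is to use the consumer's optimality conditions in place of the firm's. Let $R_i$ be firm $i$'s revenue, $m_i$ its log materials, $\theta_i$ its output elasticity of materials, and $c$ consumers' spending outside the industry. The integrability condition of Antonelli (1886) implies

$$
\frac{1}{\theta_j}\frac{\partial R_i}{\partial m_j}-\frac{1}{\theta_i}\frac{\partial R_j}{\partial m_i}
=R_j\frac{\partial R_i}{\partial c}-R_i\frac{\partial R_j}{\partial c}. \tag{1}
$$

Output prices and quantities do not appear in (1), and it holds however firms choose their inputs. When the right-hand side is zero, it determines relative output elasticities. Otherwise it is not invariant to a common rescaling of the elasticities, so it carries information about their level.

We turn this observation into an identification result in three steps. The first step uses the distribution of a market's past to find markets that share the same unobserved state. The second recovers each firm's isoquants by comparing such markets. The third uses (1) to attach output levels to the isoquants.

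Our main result, Proposition 3, shows that at most one free parameter survives in each state, and that generically none does. For a common Hicks-neutral technology, Proposition 4 gives an exact boundary: the scale is unidentified under weak separability and identified as soon as separability fails at one point. Propositions 5 and 6 treat data with no variation in input prices. Proposition 7 identifies conduct.

These results have requirements of their own. We need many markets, each with all of its firms observed, and the firms must affect each other's revenues. Demand must come from a representative consumer. As in proxy methods, the unobserved state must be recoverable from observables. Our assumptions therefore do not nest those of CKS.

Several other literatures are related. Ackerberg and De Loecker (2024) show that strategic interaction supplies exogenous variation for production function estimation, and we use rivals' predetermined inputs in the same spirit. De Ridder, Grassi, and Morzenti (2025) find that revenue-based estimates are informative about markups but mismeasure their level. Kirov, Mengano, and Traina (2025) develop another revenue-based method. Koh (2024) analyzes mergers without prices, taking margins as observed and conduct as known. Berry and Haile (2014) discriminate among models of conduct with price and quantity data. Hamilton (2001) and Atkin et al. (2024) use Engel curves to infer unobserved changes in price indices. Our first step adapts an idea from work on auxiliary variables (Hyvärinen, Sasaki, and Turner, 2019; Nasr-Esfahany, Alizadeh, and Shah, 2023; Braun, Daoud, and Peña, 2026). To our knowledge, the use of integrability to identify technology and markup levels from revenue is new.

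Subsection 2.1 describes the model and Subsection 2.2 works through an example. Subsection 2.3 contains the main results. Subsections 2.4–2.6 cover constant input prices, normalization, and conduct. Section 3 concludes. The Appendix gives sufficient conditions for the assumptions and the remaining proofs.

## 2 Identification

### 2.1 Setting

We fix a period and suppress its index. A market has $N\ge2$ single-product firms. Firm $i$ uses log inputs $x_i\in\mathbb R^{d_i}$, one of which is materials $m_i$, to produce log output

$$
y_i=f_i(x_i,s). \tag{2}
$$

The unobserved *market state* $s\in\mathcal S\subset\mathbb R^n$ collects the shocks to productivity, demand, input supply, and conduct of all firms. Its dimension is unknown, its components may be dependent, and it may enter (2) in any way. We write $\nabla f_i$ for the gradient in $x_i$ and $\theta_i:=\partial f_i/\partial m_i$.

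A price-taking representative consumer has utility $U(c,y,s)$, where $y=(y_1,\dots,y_N)$ and $c>0$ is consumption of a numeraire. Thus $c$ equals income less industry revenue. The consumer's first-order conditions give revenues

$$
R_i=\varphi_i(c,y,s):=\frac{\partial U/\partial y_i}{\partial U/\partial c}. \tag{3}
$$

Let $J$ be the matrix with entries $J_{ij}:=\partial\varphi_i/\partial y_j$.

In the *quasi-linear model*, $U=c+V(y,s)$. This model covers populations of heterogeneous consumers without income effects. Income need not be observed in it, and $c$ is to be deleted from the observables, assumptions, and arguments below.

Firms' behavior is described by an unknown function

$$
(x,c)=\mathbb X(v,s),\qquad v=(z,\varepsilon)\in\mathcal V:=\mathcal Z\times\mathcal E. \tag{4}
$$

The observed shifters $z$ include predetermined inputs and, where available, income and market-level input prices. The unobserved vector $\varepsilon$, which may be absent, captures mixed strategies and optimization errors. We do not require $\mathbb X$ to solve any particular game.

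Let $w$ collect the observed outcomes: $R$, $x$, $c$, and input expenditures, all of which are functions of $(v,s)$. Let $h$ be a vector of lagged observables. The econometrician knows the population distribution of $(h,z,w)$ across markets.

**Assumption 1 (Regularity).** (a) The functions $f_i$, $U$, and $\mathbb X$ are smooth. The derivatives of $f_i$ in $x_i$ and of $U$ in $(c,y)$ are positive. (b) The sets $\mathcal V$ and $\mathcal S$ are open and connected, and $s$ and $\varepsilon$ have full support on $\mathcal S$ and $\mathcal E$.

**Assumption 2 (Timing).** (a) Given $h$, the shifter $z$ is independent of $s$ and has a density $q(z\mid h)$ that is positive on $\mathcal Z$. (b) The shock $\varepsilon$ is independent of $(h,z,s)$.

**Assumption 3 (Invertibility and persistence).** (a) $s=\mathbb S(z,w)$ for an unknown measurable function $\mathbb S$. (b) The conditional distribution $\pi(\cdot\mid s)$ of $h$ given $s$ has a version that is one-to-one in $s$.

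Assumption 2(a) lets investment respond to all past shocks, but not to the current innovation.

Assumption 3(a) is the market-level form of the proxy assumption. Suppose the state consists of Hicks-neutral productivities, inclusive of quality, and the revenue system is invertible in $y$. Then the assumption holds under any conduct. Further observed choices make room for further shocks. For example, the input mix can reveal labor-augmenting productivity, as in Doraszelski and Jaumandreu (2018). The wage can reveal a labor supply shock, and the materials share a shock to markups.

Assumption 3(b) says that different states tend to have different pasts. Appendix A.1 verifies it for autoregressive states. It fails if some component of $s$ is independent of the other components and of the past.

A *structure* is any specification of (2)–(4) and of the distribution of $(h,v,s)$ that satisfies Assumptions 1–3. Tildes denote an arbitrary structure that generates the same distribution of $(h,z,w)$ as the true one. When we maintain quasi-linearity or Hicks neutrality, we impose it on both structures. The next two assumptions are required only of the true structure. Call firms $i\ne j$ *linked* at a point if $J_{ij}J_{ji}\neq0$ there.

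**Assumption 4 (Interaction).** At every $(v,s)$, the matrix $J$ is nonsingular and any two firms are joined by a chain of links.

**Assumption 5 (Input variation).** For every $i$ and $(v,s)$, the Jacobian of $(x_i,y_{-i},c)$ with respect to $v$ has full row rank.

Assumption 5 does not call for firm-specific input prices. Appendix A.2 derives it from variation in capital, income, and one market-level price for each flexible input. That derivation allows arbitrary markup functions and upward-sloping input supply. Variation in $\varepsilon$ can also take the place of input prices.

Replacing $y_i$ by $y_i+a_i(s)$ and adjusting $U$ changes no observable. Hence "up to location" below allows a constant that depends on the firm and the state. In particular, we do not separate physical productivity from quality. Elasticities and markups are unaffected by these constants.

### 2.2 Identification in a Parametric Example: Nested CES Demand with an Income Effect

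Let two firms have Cobb–Douglas technologies, and let

$$
U=c\,e^{\alpha y_1}+\frac{Q^\gamma}{\gamma},\qquad Q^\rho=e^{\rho y_1}+e^{\rho y_2},\qquad 0<\gamma<\rho<1,
$$

with $\alpha\ge0$ small. With $\sigma_i:=e^{\rho y_i}/Q^\rho$, equation (3) becomes

$$
R_1=\alpha c+e^{-\alpha y_1}Q^\gamma\sigma_1,\qquad R_2=e^{-\alpha y_1}Q^\gamma\sigma_2 .
$$

Steps 1 and 2 below identify the derivatives of revenue with respect to inputs and $c$ at a fixed state. Here we take them as known.

If $\alpha=0$, then $\partial R_i/\partial m_j=-\theta_j(\rho-\gamma)Q^\gamma\sigma_1\sigma_2$ for $i\ne j$. Therefore

$$
\frac{\theta_1}{\theta_2}=\frac{\partial R_2/\partial m_1}{\partial R_1/\partial m_2}.
$$

The level of the elasticities is not identified, because multiplying log outputs by $b$ and dividing $(\rho,\gamma)$ by $b$ leaves revenues unchanged.

Now let $\alpha>0$. The data reveal $\alpha=\partial R_1/\partial c$ and hence $\sigma_1=(R_1-\alpha c)/(R_1+R_2-\alpha c)$. Moreover,

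$$
\frac{\partial\ln R_2}{\partial m_1}=-\alpha\theta_1-(\rho-\gamma)\theta_1\,\sigma_1 .
$$

The intercept of this line in $\sigma_1$ identifies $\theta_1$, and its slope then identifies $\rho-\gamma$. Finally, $\partial R_1/\partial m_2=-\theta_2(\rho-\gamma)(R_1-\alpha c)\sigma_2$ identifies $\theta_2$. The parameter $\alpha$ is seen once in monetary units and once multiplied by $\theta_1$, and the comparison fixes the scale.

### 2.3 Nonparametric Identification

#### 2.3.1 Step 1: Identification of the Market State

Fix a positive density $q_0$ on $\mathcal Z$, and let $P^*$ be the probability measure obtained by weighting observations by $q_0(z)/q(z\mid h)$. Let $\Pi(z,w)$ be the distribution of $h$ given $(z,w)$ under $P^*$. This object is determined by the data. The next proposition shows that it labels the state.

**Proposition 1.** *Under Assumptions 1–3, $\Pi(z,w)=\pi(\cdot\mid s)$ almost surely. For almost every $s$ there is a state $\tilde s$ of the competing structure such that $\tilde{\mathbb S}(z,w)=\tilde s$ almost surely given $s$, and*

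$$
R(v,s)=\tilde\varphi\big(c(v,s),\tilde f(x(v,s),\tilde s),\tilde s\big)\quad\text{for all }v\in\mathcal V. \tag{5}
$$

*Proof.* By Assumption 2, the weighting preserves null sets and the distribution of $(h,s)$, and it makes $v$ independent of $(h,s)$. Under $P^*$, the distribution of $h$ given $(v,s)$ is therefore $\pi(\cdot\mid s)$. The pair $(z,w)$ is a function of $(v,s)$, and $s$ is a function of $(z,w)$. Iterated expectations give the first claim.

The same argument applies to the competing structure. Hence

$$
\Pi(z,w)=\tilde\pi\big(\cdot\mid\tilde{\mathbb S}(z,w)\big)
\quad\text{and}\quad
R=\tilde\varphi\big(c,\tilde f(x,\tilde{\mathbb S}(z,w)),\tilde{\mathbb S}(z,w)\big)
$$

almost surely. These statements involve only observables, so they also hold almost surely under the true structure. For almost every $s$, therefore, $\tilde{\mathbb S}(z,w)$ is almost surely the unique point $\tilde s$ with $\tilde\pi(\cdot\mid\tilde s)=\pi(\cdot\mid s)$. Given $s$, the vector $v$ has full support on $\mathcal V$. Thus (5) holds on a dense set, and by continuity everywhere. ∎

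#### 2.3.2 Step 2: Identification of Isoquants

Fix $s$ and $\tilde s$ as in Proposition 1. We regard $x$, $c$, $R$, $y$, $J$, and $\tilde y_i:=\tilde f_i(x_i,\tilde s)$ as functions on $\mathcal V$, and $d$ denotes the differential in $v$. A small change in $v$ that leaves all revenues and $c$ unchanged must leave all outputs unchanged. Each firm's inputs then move along an isoquant.

**Proposition 2.** *Under Assumptions 1–5, there are smooth functions $\kappa_i>0$ on $\mathcal V$, each locally a function of $y_i$ alone, such that*

$$
\nabla\tilde f_i=\kappa_i\nabla f_i,\qquad \tilde J_{ij}=\frac{J_{ij}}{\kappa_j},\qquad \frac{\partial\tilde\varphi}{\partial c}=\frac{\partial\varphi}{\partial c}. \tag{6}
$$

*In particular, marginal rates of technical substitution and the revenue effects $\partial R_i/\partial m_j:=J_{ij}\theta_j$ and $\partial R_i/\partial c:=\partial\varphi_i/\partial c$ are identified.*

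*Proof.* Differentiating (3) and (5) gives

$$
dR=J\,dy+\frac{\partial\varphi}{\partial c}\,dc=\tilde J\,d\tilde y+\frac{\partial\tilde\varphi}{\partial c}\,dc. \tag{7}
$$

By Assumption 5, the $N+1$ differentials $(dy,dc)$ are linearly independent. Since $J$ is nonsingular, $(dR,dc)$ spans the same space. By (7), this space lies in the span of the $N+1$ differentials $(d\tilde y,dc)$, so the two spans coincide. We can therefore write $d\tilde y_i=\kappa_i\,dy_i+\sum_{j\ne i}a_j\,dy_j+a_0\,dc$, that is,

$$
(\nabla\tilde f_i-\kappa_i\nabla f_i)\cdot dx_i=\sum_{j\ne i}a_j\,dy_j+a_0\,dc .
$$

The differentials $(dx_i,dy_{-i},dc)$ are linearly independent, so every coefficient vanishes. This proves the first equality in (6) and shows that $\kappa_i=\tilde\theta_i/\theta_i$ is smooth and positive.

Near any point, complete $(y,c)$ to a coordinate system on $\mathcal V$. Because $d\tilde y_i=\kappa_i\,dy_i$, the function $\tilde y_i$ depends locally on $y_i$ alone, and so does its derivative $\kappa_i$. Substituting $d\tilde y_j=\kappa_j\,dy_j$ into (7) and comparing coefficients gives the rest of (6). ∎

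**Remark 1.** Nonsingularity of $J$ excludes an exogenously fixed industry expenditure. It can be dropped if $(x,c)$ has full rank in $v$. In that case (7) gives $J_{ji}\nabla f_i=\tilde J_{ji}\nabla\tilde f_i$ directly, and $J_{ji}\ne0$ for some $j$.

#### 2.3.3 Step 3: Identification of Production Function and Markup

Step 2 leaves one unknown increasing transformation for each firm. To restrict these transformations, differentiate (3). With subscripts on $U$ denoting derivatives,

$$
J_{ij}-\varphi_j\frac{\partial\varphi_i}{\partial c}
=\frac{U_{ij}}{U_c}-\frac{U_iU_{cj}+U_jU_{ci}}{U_c^2}+\frac{U_iU_jU_{cc}}{U_c^3}.
$$

The right-hand side is symmetric in $(i,j)$. This is Antonelli's condition (see Samuelson, 1950), and it can be written as

$$
J_{ij}-J_{ji}=R_j\frac{\partial\varphi_i}{\partial c}-R_i\frac{\partial\varphi_j}{\partial c}
=R_j^2\,\frac{\partial(\varphi_i/\varphi_j)}{\partial c}. \tag{8}
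$$

Equation (1) is (8) expressed in terms of inputs.

We call preferences *separable at $s$* if $\partial(\varphi_i/\varphi_j)/\partial c=0$ for all $i$, $j$, and $v$. This is the local form of weak separability, $U=W(c,V(y,s),s)$. By (8), it is equivalent to symmetry of $J$.

Let $\mathcal D(s)$ be the linear space of smooth functions $\delta:\mathcal V\to\mathbb R^N$ such that each $\delta_i$ is locally a function of $y_i$ alone and

$$
\delta_jJ_{ij}=\delta_iJ_{ji}\quad\text{for all }i\neq j. \tag{9}
$$

**Proposition 3 (Main result).** *Under Assumptions 1–5, the following hold for almost every $s$.*

*(a) There is $\delta\in\mathcal D(s)$ such that $\nabla\tilde f_i=\nabla f_i/(1+\delta_i)$ for every firm.*

*(b) The space $\mathcal D(s)$ has dimension at most one. If one component of $\delta\in\mathcal D(s)$ vanishes at one point, then $\delta\equiv0$.*

*(c) If preferences are separable at $s$, then $\mathcal D(s)$ consists of the constant multiples of $(1,\dots,1)$. All production functions are identified, on the inputs used in state $s$, up to location and one common scale $b(s)>0$.*

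*(d) Suppose two firms $i$ and $j$ are linked at some $v$, and that on no neighborhood of $v$ is $J_{ij}/J_{ji}$ the product of a function of $y_i$ and a function of $y_j$. Then $\mathcal D(s)=\{0\}$. All output elasticities and returns to scale of all firms are identified exactly.*

*Proof.* (a) Both structures satisfy (8). By (5) and (6), the middle expression in (8) is the same for both. Hence

$$
\frac{J_{ij}}{\kappa_j}-\frac{J_{ji}}{\kappa_i}=J_{ij}-J_{ji},
$$

which is (9) for $\delta_i:=1/\kappa_i-1$.

(b) Suppose one component of $\delta$ vanishes at $v_0$. By (9), so does the component of each firm linked to that firm. Assumption 4 then gives $\delta(v_0)=0$.

Choose a box around $v_0$ in coordinates that include $y$. Take it small enough that each $\delta_i$ depends only on $y_i$ and the links at $v_0$ persist. For any $i$, choose a firm $j$ linked to it. On the slice $y_j=y_j(v_0)$ we have $\delta_j=0$, so $\delta_i=0$ there by (9). This slice contains every value that $y_i$ takes in the box, so $\delta_i=0$ on the whole box.

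The zero set of $\delta$ is thus open, closed, and nonempty. Since $\mathcal V$ is connected, $\delta\equiv0$. It follows that the linear map $\delta\mapsto\delta_1(v_0)$ is injective, which bounds the dimension by one.

(c) Since $J$ is symmetric, (9) and Assumption 4 make all components of $\delta$ equal at each point. Their common value is locally a function of $y_1$ alone and also of $y_2$ alone, so it is constant. Conversely, constant multiples of $(1,\dots,1)$ solve (9). With $b(s):=1/(1+\delta_1)$, the function $\tilde y_i-b(s)y_i$ has zero differential and is constant on $\mathcal V$.

(d) By (b), no component of a nonzero $\delta\in\mathcal D(s)$ vanishes anywhere. Equation (9) would then give $J_{ij}/J_{ji}=\delta_i/\delta_j$ near $v$, contrary to the hypothesis. ∎

Appendix A.3 proves a local converse to (a): every $\delta\in\mathcal D(s)$ with all $1+\delta_i>0$ comes from technologies and a utility function that reproduce the revenues.

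**Remark 2 (Case (d) is generic).** The hypothesis of (d) holds if $\partial(J_{ij}/J_{ji})/\partial c\ne0$ at a single point where $i$ and $j$ are linked. Since $J_{ij}=U_{ij}/U_c-U_iU_{cj}/U_c^2$, this derivative is affine in $U_{ccj}$, with slope $-U_i/(U_c^2J_{ji})\neq0$. It is therefore nonzero for an open and dense set of third derivatives of $U$ at that point. The hypothesis can also be checked without knowing the true structure, because (6) changes the ratio only by the factor $\kappa_i/\kappa_j$.

To pass from elasticities to markups, we use the usual cost minimization condition. Let $M_i$ denote expenditure on materials.

**Corollary 1.** *Let Assumptions 1–5 hold, and let each firm minimize the cost of its flexible inputs while taking the price of materials as given. Markups are identified exactly in case (d) and up to the common factor $b(s)$ in case (c). In every case, the markdown on any other flexible input is identified exactly.*

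*Proof.* Cost minimization gives the markup $\mu_i=\theta_iR_i/M_i$, so $\tilde\mu_i=\mu_i/(1+\delta_i)$. Consider another flexible input with elasticity $\theta_i^l$ and expenditure $M_i^l$. The ratio of its marginal expense to its price is $(\theta_i^l/\theta_i)(M_i/M_i^l)$, as in Dobbelaere and Mairesse (2013). This ratio is identified by (6). ∎

The conclusion is sharper for the kind of technology studied by CKS.

**Assumption 6 (Common Hicks-neutral technology).** The state is $s=(\omega,u)$, technology is $f_i(x_i,s)=f(x_i)+\omega_i$, and $U$ depends on $s$ only through $u$. The set $\mathcal X$ of input bundles used by some firm at some $(v,s)$ is connected.

**Proposition 4.** *Under Assumptions 1–6, $f$ is identified on $\mathcal X$ up to location and a single scale $b$.*

*(a) If $\partial(\varphi_i/\varphi_j)/\partial c\neq0$ for one pair of firms at one point $(v,s)$, then $b=1$.*

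*(b) Suppose instead that $U$ is quasi-linear, or that $U=W(c,V(y,u),u)$ with $W$ and $V$ smooth with positive derivatives in $(c,V)$ and $y$, and $(c,V)$ confined in the data to a compact subset of $(0,\infty)\times\mathbb R$. Then every $b>0$ is consistent with the data.*

*Proof.* Define $\delta(x):=(\partial f/\partial m)/(\partial\tilde f/\partial m)-1$. By Proposition 3(a), for almost every $s$,

$$
\nabla\tilde f(x_i)=\frac{\nabla f(x_i)}{1+\delta(x_i)},\qquad \delta(x_j)J_{ij}=\delta(x_i)J_{ji}. \tag{10}
$$

Continuity and full support extend (10) to every $(v,s)$. The set $\mathcal X$ is open by Assumption 5. Equality of the mixed partial derivatives of $\tilde f$ then gives $\nabla\delta=\beta\,\nabla f$ on $\mathcal X$ for some scalar function $\beta$.

Fix $(v,s)$, a firm $i$, and a firm $j$ linked to it. Move in a direction that raises $\omega_i$ at unit rate, holds the rest of $s$ fixed, and adjusts $v$ so that $(c,y)$ does not change. Assumption 5 makes this possible. In this direction $J$ and $f(x_j)$ have zero derivative, while $f(x_i)$ has derivative $-1$. Differentiating the second equation in (10) gives $\beta(x_i)J_{ji}=0$.

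Thus $\beta=0$ on $\mathcal X$, so $\delta$ is constant and $\tilde f=a+bf$ with $b=1/(1+\delta)$. Equation (10) now reads $\delta\,(J_{ij}-J_{ji})=0$, and (a) follows from (8). Part (b) is proved in Appendix A.3. ∎

#### 2.3.4 Comparison to Existing Identification Approaches

Bond et al. (2021) examine the response of a firm's revenue to its own input. Equation (1) uses the responses of its rivals' revenues, which their argument does not restrict.

CKS and Gandhi, Navarro, and Rivers (2020) use the profit-maximizing choice of materials to recover technology, which commits them to a model of competition. Propositions 3 and 4 use no optimality condition of any firm. The scale indeterminacy in CKS arises from a single firm's revenue equation. Proposition 4 shows that, once the whole demand system is taken into account, it survives only under separability.

Interaction is essential to our argument. If $U=c+\sum_iV_i(y_i,s)$, any increasing transformation of each $y_i$ can be offset by a change in $V_i$. Oligopoly supplies the cross effects that make a model of conduct unnecessary.

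### 2.4 Extension to Data without Input Price Variation

Many datasets contain no variation in input prices, and Assumption 5 may then fail. Hicks neutrality provides a substitute, because it lets us pool the symmetry restrictions across states. In this subsection we maintain the quasi-linear model and $y_i=f_i(x_i)+\omega_i$, where $\omega_i$ is a component of $s$.

Let $e_i$ be the $i$th unit vector of $\mathbb R^N$, and let $\partial_\xi$ denote the derivative in a direction $\xi$ of $v$. For input bundles $(\bar x_i,\bar x_j)$, let $L_{ij}(\bar x_i,\bar x_j)\subset\mathbb R^{d_i+d_j}$ be the span of the vectors

$$
(\partial_\xi x_i,\,-\partial_{\xi'}x_j)\quad\text{with}\quad\partial_\xi R=e_j,\quad\partial_{\xi'}R=e_i, \tag{11}
$$

taken over all $(v,s)$ at which $(x_i,x_j)=(\bar x_i,\bar x_j)$. These vectors record how each firm's inputs move when only the other firm's revenue changes.

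**Assumption 7 (Rank).** For each pair $i\ne j$, there is a dense set of $(v,s)$ at which $(x_i,x_j)$ has full rank in $(v,s)$ and $\dim L_{ij}(x_i,x_j)=d_i+d_j-1$.

**Proposition 5.** *In this model, Assumptions 1–3 and 7 identify $f_1,\dots,f_N$ on their observed domains up to location and one common scale.*

*Proof.* By (5), $dR=\tilde J\,d\tilde y$ with $\tilde J$ symmetric. For almost every $s$ and all $v$, $\xi$, and $\xi'$, therefore,

$$
\sum_l\partial_{\xi'}R_l\;\nabla\tilde f_l(x_l)\cdot\partial_\xi x_l=\sum_l\partial_\xi R_l\;\nabla\tilde f_l(x_l)\cdot\partial_{\xi'}x_l .
$$

By continuity this holds for every $s$. Applied to the directions in (11), it says that $(\nabla\tilde f_i,\nabla\tilde f_j)$ is orthogonal to $L_{ij}$. The true gradients are orthogonal to $L_{ij}$ for the same reason. On the dense set in Assumption 7, the two vectors are thus proportional.

Let $\kappa_i(x_i):=\tilde\theta_i(x_i)/\theta_i(x_i)$. By continuity, $\nabla\tilde f_i=\kappa_i\nabla f_i$ and $\kappa_i(x_i)=\kappa_j(x_j)$ at every $(v,s)$. Differentiating the last equality where $(x_i,x_j)$ has full rank gives $\nabla\kappa_i(x_i)=0$ on a dense set, and hence at every $(v,s)$. Since $\mathcal V\times\mathcal S$ is connected, all $\kappa_i$ equal one constant $b$, and $\tilde f_i(x_i)-bf_i(x_i)$ is constant. ∎

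Assumption 7 holds in the oligopoly model of Atkeson and Burstein (2008). Let

$$
V=\frac{Q^\gamma}{\gamma},\qquad Q^\rho=\sum_ie^{\rho y_i},\qquad 0<\gamma<\rho<1.
$$

Let $s=\omega$ and $x_i=(m_i,k_i)$, and let $v=(k_1,\dots,k_N)$ consist of the predetermined inputs alone. The price of materials is one in every market. Each firm sets a markup $\mu(\sigma_i)$ that depends on its revenue share $\sigma_i$, so that

$$
\ell_i(x_i):=m_i-\ln\theta_i(x_i)=\ln R_i-\ln\mu(\sigma_i). \tag{12}
$$

**Proposition 6.** *Let $N\ge3$, let Assumption 1 hold, and let $\nabla f_i$ and $\nabla\ell_i$ be linearly independent everywhere for each $i$. Suppose that $\mu$ is positive and real analytic on an open interval containing $[0,1]$, that $\mu'(0)\ne0$, and that $\mu$ is not affine. Then Assumption 7 holds.*

The proof is in Appendix A.4. The independence condition says that predetermined inputs affect marginal cost at given output, as they do with Cobb–Douglas technology. The conditions on $\mu$ hold under Cournot competition, where $\mu=1/[\rho-(\rho-\gamma)\sigma]$. They also hold under Bertrand competition, where $\mu=\eta/(\eta-1)$ with $\eta=(1-\sigma)/(1-\rho)+\sigma/(1-\gamma)$.

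The econometrician need not know that demand is CES or which game is played. The competing structures in Proposition 5 have arbitrary $V$ and arbitrary conduct.

### 2.5 Fixing Normalization across Markets

When $\mathcal D(s)\neq\{0\}$, Proposition 3(b) shows that one number per state removes the remaining ambiguity. It suffices to know one firm's returns to scale at one input bundle used in that state. It also suffices to observe one firm's output quantity. Either forces a component of $\delta$ to vanish, and so identifies the elasticities of all firms.

Less is needed to compare markets. Suppose preferences are separable and one firm's technology is homogeneous of an unknown degree that does not vary with $s$. This allows arbitrary factor-augmenting productivity. Then $b(s)$ is the ratio of the degrees in the two structures, and so it is the same in all states. All markup ratios across firms and markets are identified.

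### 2.6 Identification of Conduct and Welfare Effects

Conduct can be learned even when the scale cannot. Define

$$
B_i:=\frac{1}{M_i}\frac{\partial R_i}{\partial m_i}=\frac{J_{ii}}{R_i/\mu_i}.
$$

This is the revenue from an extra dollar of materials when rivals' outputs are held fixed. It is identified by Proposition 2.

**Proposition 7.** *Consider the quasi-linear model under the conditions of Corollary 1. Maintain that $J_{ij}<0$ for $i\ne j$ and that $\operatorname{diag}(R)-J$ is positive definite, which is the consumer's strict second-order condition.*

*(a) $B_i<1$ under Bertrand competition, $B_i=1$ under Cournot competition, and $B_i>1$ under joint profit maximization.*

*(b) If Bertrand behavior is maintained for at least one firm, then $b(s)=1$.*

*Proof.* (a) The marginal cost of log output is $R_i/\mu_i>0$. A Cournot firm equates it to $J_{ii}$. A cartel equates it to $\sum_jJ_{ji}<J_{ii}$. A Bertrand firm holds rivals' prices fixed, so that $dR_j=R_j\,dy_j$ for $j\ne i$. Its first-order condition is the case $b=1$ of

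$$
\frac{R_i}{\mu_i}=J_{ii}+J_{i,-i}\big(b\operatorname{diag}(R_{-i})-J_{-i,-i}\big)^{-1}J_{-i,i}. \tag{13}
$$

The last term is positive because $J$ is symmetric, $J_{-i,i}\ne0$, and the matrix in parentheses is positive definite.

(b) A competing structure has $\tilde\mu_i=b\mu_i$ and $\tilde J=J/b$, where $b=b(s)$. Its Bertrand condition, multiplied by $b$, is (13), and the matrix in parentheses is again positive definite. On the interval of $b$ where this is so, the right-hand side of (13) is strictly decreasing. Hence $b=1$. ∎

Once $\delta=0$ has been established, $dy$ is identified, and with it the consumer's indifference relation $dc+\sum_iR_i\,dy_i=0$. In the quasi-linear model, the change in $V$ between two allocations reached in the same state is $\int\sum_iR_i\,dy_i$ along any path in $\mathcal V$ that joins them. Welfare comparisons on the support of the data thus need neither homotheticity nor a single aggregator.

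## 3 Concluding Remarks

The effects of firms on each other's revenues contain enough information to recover their technologies without a model of competition. This remains true with non-neutral productivity and market power in input markets. The level of markups is recovered as well under generic non-separable preferences, and under Bertrand competition with quasi-linear utility.

These are identification results, and we have not developed an estimator. Inference on the level will be imprecise when preferences are close to separable, and inference on technology will be imprecise when cross effects are small. The argument also relies on a representative consumer, which need not exist when income effects differ across households. Allowing for such heterogeneity, and for unobserved rivals, remains open.

## Appendix A: Calculations and Proofs

### A.1 Sufficient Conditions for Assumption 3(b)

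**Lemma A.1.** *Assumption 3(b) holds in each of the following cases.*

*(a) $s=\bar s(h)+\zeta$, where $\bar s(h)$ has full support on $\mathbb R^n$, and $\zeta$ is independent of $h$ with a bounded, continuous, positive density $g$.*

*(b) Given $h$, the state is $N(\bar s(h),\Sigma)$ truncated to $\mathcal S$, where $\Sigma$ is nonsingular and $\bar s(h)$ is not concentrated on a hyperplane.*

*Proof.* (a) By Bayes' rule, $\pi(dh\mid s)$ is proportional to $g(s-\bar s(h))P(dh)$. Suppose $\pi(\cdot\mid s)=\pi(\cdot\mid s')$. Continuity and full support give $g(s-t)=Cg(s'-t)$ for a constant $C$ and all $t\in\mathbb R^n$. Integrating over $t$ gives $C=1$, so $g$ is invariant under translation by $s-s'$. A probability density has no nonzero period, so $s=s'$.

(b) The density of $\pi(\cdot\mid s)$ with respect to $\pi(\cdot\mid s')$ is proportional to $\exp\{(s-s')^{\top}\Sigma^{-1}\bar s(h)\}$. This is almost surely constant only if $s=s'$. ∎

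If $h$ contains last period's observables, it reveals last period's state. Case (a) then covers vector autoregressions with a nonsingular coefficient matrix and dependent innovations.

### A.2 A Sufficient Condition for Assumption 5

Let $x_i$ consist of flexible inputs $x_{ia}$, $a\in\mathcal A$, and predetermined inputs $k_i$. Expenditure on input $a$ is $e^{p_a}C_{ia}(x_{ia},s)$, where $p_a$ is common to the market and $C_{ia}$ may reflect an upward-sloping supply curve. Let $v=(k,p,I)$, where $I$ is income.

Let markups be given by arbitrary smooth functions $\mu_i(c,y,s)$. This includes Cournot, Bertrand, and collusive conduct. Define

$$
\ell_{ia}:=\ln\frac{\partial C_{ia}/\partial x_{ia}}{\partial f_i/\partial x_{ia}},\qquad G_i:=\ln\frac{\varphi_i}{\mu_i}.
$$

The equilibrium conditions are

$$
p_a+\ell_{ia}(x_i,s)=G_i(c,y,s)\ \text{ for all }i,a,\qquad c+\sum_i\varphi_i(c,y,s)=I. \tag{A.1}
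$$

**Lemma A.2.** *Suppose the Jacobian of (A.1) in the flexible inputs and $c$ is nonsingular. Suppose also that, for each firm $j$, the vectors $\nabla f_j$ and $\nabla\ell_{ja}$, $a\in\mathcal A$, are linearly independent. Then Assumption 5 holds.*

*Proof.* Take any target $(dx_i,dy_{-i},dc)$. It determines $dy_i$, every $dG_j$, and, through the budget constraint, $dI$. Set $dp_a=dG_i-\nabla\ell_{ia}\cdot dx_i$. For each $j\ne i$, linear independence lets us choose $dx_j$ with

$$
\nabla f_j\cdot dx_j=dy_j,\qquad\nabla\ell_{ja}\cdot dx_j=dG_j-dp_a\quad(a\in\mathcal A).
$$

These changes solve the linearization of (A.1). By nonsingularity, they are the equilibrium response to the implied $(dk,dp,dI)$. Every target is therefore attained. ∎

### A.3 Converse to Proposition 3(a) and Proof of Proposition 4(b)

We use the following form of the Frobenius theorem. If smooth functions $\tilde\varphi_i(c,\tilde y)$ satisfy (8) on an open set, then near each point there is a smooth $\tilde U$ with $\tilde U_c>0$ and $\tilde U_i/\tilde U_c=\tilde\varphi_i$.

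*Converse to Proposition 3(a).* Let $\delta\in\mathcal D(s)$ have all $1+\delta_i>0$, and write $\delta_i=\Delta_i(y_i)$ near a given point. Choose $\Gamma_i$ with $\Gamma_i'=1/(1+\Delta_i)$, and define

$$
\tilde f_i=\Gamma_i\circ f_i,\qquad\tilde\varphi\big(c,\Gamma_1(y_1),\dots,\Gamma_N(y_N)\big)=\varphi(c,y,s).
$$

Revenues are unchanged, and $\tilde J_{ij}=(1+\delta_j)J_{ij}$. By (9), $\tilde J_{ij}-\tilde J_{ji}=J_{ij}-J_{ji}$, so $\tilde\varphi$ satisfies (8). It does so on an open set, by Assumption 5. The Frobenius theorem supplies a utility function near the given point. ∎

*Proof of Proposition 4(b).* Set $\tilde f=bf$ and $\tilde s=(b\omega,u)$, and keep firms' behavior unchanged. In the quasi-linear case, $\tilde U=c+bV(\tilde y/b,u)$ reproduces all revenues.

In the other case, let $\lambda:=W_V/W_c$. Using a smooth cutoff, replace $\lambda$ by a positive smooth function that agrees with it near the given compact set and equals one outside a larger compact subset of $(0,\infty)\times\mathbb R$. Extend it by one to all $(c,V)\in\mathbb R^2$. For each $u$, the equation $dc/dV=-b\lambda(c,V,u)$ has a bounded right-hand side, so its solutions exist for all $V$.

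Let $\tilde W(c,V,u)$ be the value at $V=0$ of the solution through $(c,V)$. Then $\tilde W$ is smooth, $\tilde W_c>0$, and $\tilde W_V=b\lambda\tilde W_c$. The utility function $\tilde U=\tilde W(c,V(\tilde y/b,u),u)$ gives $\tilde U_i/\tilde U_c=\lambda\,\partial V/\partial y_i=R_i$ on the support. The new structure satisfies Assumptions 1–3 and 6 and generates the same data. ∎

Both constructions preserve isoquants and hence cost minimization. By continuity, they also preserve the consumer's strict second-order conditions on compact sets when $\delta$ is small or $b$ is near one.

### A.4 Proof of Proposition 6

Let $E:=\sum_iR_i$, $A:=1/\gamma-1/\rho>0$, and $\chi(\sigma):=\sigma\mu'(\sigma)/\mu(\sigma)$. The revenue system has the inverse

$$
y_i(R)=\rho^{-1}\ln R_i+A\ln E .
$$

*The equilibrium manifold.* Let $\mathcal M$ be the set of $(x,R)$ that satisfy (12) for all firms. Since $\nabla\ell_i\ne0$, it is a manifold of dimension $\sum_id_i$, on which $R$ has full rank. The equilibrium map $(k,\omega)\mapsto(x,R)$ has the smooth left inverse $(x,R)\mapsto(k,\,y(R)-f(x))$, and its domain also has dimension $\sum_id_i$. It is therefore a diffeomorphism onto an open subset $\mathcal M_0$ of $\mathcal M$. Directions in $v$ correspond to the tangent vectors of $\mathcal M$ with $\nabla f_l\cdot dx_l=dy_l(R)$ for all $l$.

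*Reduction to a plane curve.* Fix $i\ne j$. Because $\nabla f_l$ and $\nabla\ell_l$ are independent for each $l$, directions in $v$ with $dR=e_j$ exist. The only restrictions that such a direction places on $dx_i$ are

$$
\nabla f_i\cdot dx_i=\frac AE,\qquad\nabla\ell_i\cdot dx_i=\frac{\chi(\sigma_i)}{E}.
$$

The same holds with $i$ and $j$ exchanged. Consider the surjective linear map

$$
(t_i,t_j)\mapsto(\nabla f_i\cdot t_i,\ \nabla\ell_i\cdot t_i,\ -\nabla f_j\cdot t_j,\ -\nabla\ell_j\cdot t_j)\in\mathbb R^4 .
$$

Taking differences of the vectors (11) shows that $L_{ij}$ contains the kernel of this map. The image of $L_{ij}$ is spanned by the vectors $(A,\chi(\sigma_i),A,\chi(\sigma_j))$. Hence $\dim L_{ij}=d_i+d_j-1$ if the points $(\chi(\sigma_i),\chi(\sigma_j))$ attained at the given $(x_i,x_j)$ do not lie on one line.

Equation (12) can be written as $\ell_l(x_l)=\ln E+\ln(\sigma_l/\mu(\sigma_l))$. Since $N\ge3$, the variables $(\sigma_i,\sigma_j,E)$ can be moved independently. Consider a point with $\chi(\sigma_i)\ne1$ and $\chi(\sigma_j)\ne1$. Any change in $(x_i,x_j,E)$ can there be offset in (12) by changes in $\sigma_i$, $\sigma_j$, and the other firms' inputs. Thus $(x_i,x_j,E)$ has full rank on $\mathcal M_0$ at that point, which gives the first requirement of Assumption 7.

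It also gives a curve in $\mathcal M_0$, parametrized by $t=-\ln E$, along which $(x_i,x_j)$ is fixed. On this curve $d\sigma_l/dt=\sigma_l/(1-\chi(\sigma_l))$ for $l=i,j$. Define

$$
T:=\frac{\sigma}{1-\chi(\sigma)}\frac{d}{d\sigma},\qquad\Lambda:=\frac{T^2\chi}{T\chi}.
$$

The plane curve $t\mapsto(\chi(\sigma_i),\chi(\sigma_j))$ has linearly independent velocity and acceleration, and so does not lie on a line, whenever

$$
T\chi(\sigma_i)\ne0,\qquad T\chi(\sigma_j)\ne0,\qquad\Lambda(\sigma_i)\neq\Lambda(\sigma_j). \tag{A.2}
$$

*Density.* The function $\chi$ is analytic, with $\chi(0)=0$ and $\chi'(0)\ne0$. Hence $1-\chi$ and $T\chi$ have only isolated zeros, and $\Lambda$ is a ratio of analytic functions. Both $T\chi$ and $T^2\chi$ equal $\chi'(0)\sigma+O(\sigma^2)$, so $\Lambda\to1$ as $\sigma\to0$.

Suppose $\Lambda$ were constant on some interval. By analyticity it would equal one wherever it is defined. Then $T(T\chi-\chi)=0$ for small $\sigma>0$, and letting $\sigma\to0$ gives $T\chi=\chi$, that is, $\sigma\chi'=\chi(1-\chi)$. The definition of $\chi$, however, implies

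$$
\sigma\chi'=\chi(1-\chi)+\sigma^2\mu''/\mu .
$$

So $\mu''=0$ near zero and $\mu$ would be affine, a contradiction.

Thus $\Lambda$ is constant on no interval, and the pairs $(\sigma_i,\sigma_j)$ that satisfy $\chi(\sigma_i)\ne1$, $\chi(\sigma_j)\ne1$, and (A.2) are dense. The map from $\mathcal M_0$ to $(\sigma_i,\sigma_j)$ is open, so the preimage of these pairs is dense in $\mathcal M_0$. Assumption 7 follows. ∎
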